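# Unirationality of supersingular Hilbert schemes and generalized Kummer varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $n\ge 2$, the Hilbert scheme of $n$ points on a K3 surface in positive characteristic is unirational if and only if the surface is supersingular. This includes the generic case, Artin invariant ten, where unirationality of the surface itself is open in odd characteristic. We prove the corresponding statement for generalized Kummer varieties. This establishes the unirationality conjecture of Fu and Li for both of Beauville's series in all dimensions greater than two.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A variety is *unirational* if it is dominated, possibly inseparably, by a projective space. A K3 surface is *supersingular* if its Picard number is $22$. Its Picard lattice then has discriminant $-p^{2\sigma}$, where $1\le\sigma\le10$ is the *Artin invariant*. These surfaces form a nine-dimensional family whose general member has $\sigma=10$.

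Unirational K3 surfaces are supersingular. Dolgachev's surfaces of Kummer type in characteristic two are examples [Do]. Artin, Rudakov, Shafarevich and Shioda conjectured the converse. Fu and Li [FL, Conjecture A] extended the conjecture to symplectic varieties. The basic examples of these are Beauville's two series: the Hilbert schemes $X^{[n]}$ of K3 surfaces and the generalized Kummer varieties $K_n(A)$ of abelian surfaces.

### Previous results

- Supersingular K3 surfaces are unirational for $p=2$ (Rudakov–Shafarevich [RS1]). Supersingular Kummer surfaces are unirational (Shioda [Sh]).
- The general proof proposed in [Li] has a gap, found by Bragg and Lieblich [BL2].
- Zou [Zo] recently proved unirationality for $\sigma\le9$. He also treated the surfaces with $\sigma=10$ that have an elliptic fibration with supersingular generic fibre. The general case $\sigma=10$, $p$ odd, remains open.
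- Fu and Li [FL] proved their conjecture for moduli spaces of sheaves on $X$, under numerical conditions, *assuming that $X$ is unirational*. For supersingular $K_n(A)$ they proved rational chain connectedness.

### New results

**Theorem A.** *Let $X$ be a K3 surface over $k$ and let $n\ge2$. Then $X^{[n]}$, or equivalently $\operatorname{Sym}^nX$, is unirational if and only if $X$ is supersingular.*

**Theorem B.** *Let $A$ be an abelian surface over $k$, and let $n\ge1$ with $p\nmid n+1$. Then $K_n(A)$ is unirational if and only if $A$ is supersingular.*

To my knowledge, Theorem A is new for every $n\ge2$ when $X$ is a general supersingular surface in odd characteristic, and Theorem B is new for $n\ge2$. Section 8 gives the consequences for moduli spaces of sheaves.

Theorem A characterizes supersingularity by unirationality, with no restriction on $p$ or $\sigma$. I do not prove that $X$ itself is unirational when $\sigma=10$.

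### Method

We construct a rationally parametrized family of dominant self-maps, defined up to inseparability, and iterate it.

For $g=2,3$, the variety $X^{[g]}$ is birational to the relative Jacobian $M$ of a linear system of curves. The Brauer group of $X$ gives a family $P\to\mathbb A^1$ of twisted Jacobians. The $p$-th power map $P\to M$ has rational curves as fibres. We deform an automorphism of $X$ to a self-map of $P$, and show that it sends these curves to curves with nonconstant image in $M$.

The use of Brauer classes in families goes back to Artin [Ar], Liedtke [Li] and Bragg–Lieblich [BL1]. Zou pushes rational curves forward from twists by multiplication by $p$. The use of abelian fibrations on symmetric products is modelled on Hassett–Tschinkel [HT]. Proposition 2.1 adapts the construction of rational quotients by Campana and Kollár–Miyaoka–Mori.

## 2. A criterion for unirationality

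Write $L^{\rm pf}$ for the perfect closure of a field $L$. Let $M$ be a projective variety and put $L=k(M)^{\rm pf}$. A *sweep* of $M$ is a $k$-embedding
$$\Theta:L\longrightarrow L(z_1,\dots,z_r)^{\rm pf},$$
where the $z_i$ are indeterminates. Up to purely inseparable extensions, this is a dominant rational map $M\times\mathbb A^r\dashrightarrow M$. The sweep is *nontrivial* if $\Theta(L)\not\subset L$.

Call $M$ *primitive* if every field $k\subsetneq\mathbb F\subset k(M)$ stable under all birational automorphisms has transcendence degree $\dim M$. Both notions depend only on $k(M)$.

**Proposition 2.1.** *A primitive variety with a nontrivial sweep is unirational.*

*Proof.* Let $\mathbb F$ be the field of all $f\in L$ such that $\Theta(f)\in L$ for every sweep $\Theta$. It is algebraically closed in $L$, because $L$ is algebraically closed in $L(z)^{\rm pf}$. It is stable under birational automorphisms and is not $L$. Primitivity, applied to $\mathbb F\cap k(M)$, gives $\mathbb F=k$.

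A sweep $\Psi$ is an $L(z)^{\rm pf}$-point of $M$ that is generic over $k$. Its closure $Z_\Psi\subset M_L$ is geometrically integral. Choose $\Psi$ with $\dim Z_\Psi$ maximal.

Let $\Theta$ be any sweep, with new variables $w$. Extend it to $L(z)^{\rm pf}\to L(w,z)^{\rm pf}$ by fixing $z$. Then $\Theta\Psi$ is a sweep. The closure of this point over $L(w)^{\rm pf}$ is the base change of $Z_\Psi$ along $\Theta$. It lies in the base change of $Z_{\Theta\Psi}$ along the inclusion $L\subset L(w)^{\rm pf}$, and the two are equal by maximality.

Thus every $\Theta$ maps the field of definition of $Z_\Psi$ into $L$. So $Z_\Psi$ is defined over $\mathbb F=k$. It contains a point generic over $k$, so $Z_\Psi=M_L$.

For some power $q$ of $p$ we have $\Psi(k(M))\subset k(M)^{1/q}(z^{1/q})$. This gives a rational map $M'\times\mathbb A^r\dashrightarrow M$, where $k(M')=k(M)^{1/q}$. It is dominant on the generic fibre over $M'$, hence on the fibre over a general $k$-point. ∎

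The next lemma is used to check primitivity.

**Lemma 2.2.** *Let $u:V\to B$ be a morphism of smooth projective varieties whose generic fibre is a torsor under an abelian variety $\mathsf A$ over $K=k(B)$. Let $\tau\in\operatorname{Aut}(V)$ act on this fibre as translation by a point $s$ that generates a Zariski dense subgroup. Suppose there are divisor classes $h$ on $V$ and $b$ on $B$, with $b$ rational and ample, such that numerically*
$$\tau^{j*}h=j^2u^*b+O(j).$$
*Let $k\subset\mathbb F\subset k(V)$ satisfy $\tau^*\mathbb F=\mathbb F$ and $\operatorname{trdeg}\mathbb F<\dim V$. Then the group of translations fixing all elements of $\mathbb F$ has positive dimension.*

*Proof.* Let $Z\subset V_{\mathbb F}$ be the closure of the tautological $k(V)$-point. It has function field $k(V)$ and dimension $r\ge1$. The automorphism $\tau$, together with its action on $\mathbb F$, gives a semilinear automorphism of $V_{\mathbb F}$ preserving $Z$. So $(\tau^{j*}h)^r\cdot Z$ is independent of $j$, and therefore $(u^*b)^r\cdot Z=0$. Thus $u$ is not generically finite on $Z$. In other words, $k(V)$ is transcendental over $\mathbb FK$.

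Over a large algebraically closed field, the generic fibre of $u$ therefore has infinitely many points, each generic over $K$, at which the functions in $\mathbb F$ take the same values. For two such points $x,x'$ and $f\in\mathbb F$, we have $f(x+js)=f(x'+js)$ for all $j\in\mathbb Z$. By density, $f(x+a)=f(x'+a)$ as rational functions of $a\in\mathsf A$. So translation by $x'-x$ fixes $f$. ∎

The reduced identity component of this stabilizer is an abelian subvariety defined over $K^{\rm pf}$.

## 3. K3 surfaces of Artin invariant ten

In Sections 3–5, $p$ is odd and $X$ is supersingular with $\sigma=10$. By [RS2], $\operatorname{Pic}X$ is the unique even lattice of signature $(1,21)$ with discriminant group $(\mathbb Z/p)^{20}$. A *root* is a vector of square $-2$.

**Lemma 3.1.**

1. *If $F\in\operatorname{Pic}X$ and $F^2=0$, then $F\cdot\operatorname{Pic}X\subset p\mathbb Z$.*
2. *$X$ is a finite double cover of $\mathbb P^2$, and also a smooth quartic in $\mathbb P^3$.*
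3. *$X$ has an elliptic fibration all of whose fibres are integral.*

*Proof.* Let $Q$ be a maximal order in the quaternion algebra ramified at $p$ and $\infty$, with the form $x^2=-2\operatorname{Nrd}(x)$. Its discriminant group is $(\mathbb Z/p)^2$. By uniqueness,
$$N:=\operatorname{Pic}X\cong U(p)\oplus Q\oplus E_8(-p)^{\oplus2},$$
where $(a,b)^2=2pab$ on $U(p)$ and $E_8$ is positive definite. The form induced on $N/pN^\vee$ is a multiple of the norm form of $\mathbb F_{p^2}$. It is anisotropic, which proves (1).

For each $n\in\{0,1,2\}$ we now construct a primitive vector $h$ with $h^2=2n$ that is orthogonal to no root.

The roots of $Q$ are its units. They form a system $A_1$, $A_1^2$, $A_2$, or (for $p=3$) $A_2^2$. Their span is respectively $\mathbb Z$, $\mathbb Z[i]$, $\mathbb Z[\zeta_3]$ or $Q$, so it is primitive. Hence some homomorphism $Q\to\mathbb Z$ equals $1$ on the simple roots, and so takes values in $\{\pm1,\pm2\}$ on all roots. Since $Q$ has odd discriminant, the Chinese remainder theorem gives $x_0\in Q$ with
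$$\operatorname{Nrd}(x_0)\equiv-n\pmod p,\qquad x\cdot x_0\not\equiv0\pmod4\ \text{ for all roots }x\in Q.$$

Take $e_0=(v_1,v_2)$ with $v_i\in E_8\setminus2E_8$ and $|v_i|^2\in\{6,8,10\}$. Then $|e_0|^2/2$ can have any residue modulo $4$. So we can choose $e_0$ and $b\in\mathbb Z$ such that the primitive vector $h=(4,b,x_0,e_0)$ has square $2n$.

If $4\nmid a$, the squared distance from $av_i/4$ to $E_8$ is at least $3/8$. For odd $a$ it is at least $\min\{6/16,(\sqrt2-\sqrt{10}/4)^2\}$. For even $a$ it is at least $1/2$.

Suppose $r=(a,b',x,e)$ is a root orthogonal to $h$. If $n=1$, then $h+r$ is isotropic and $(h+r)\cdot h=2$, contradicting (1). In the other cases, computing $(r-ah/4)^2$ in two ways gives
$$-2+a^2n/8=(x-ax_0/4)^2+(e-ae_0/4)^2\le0.$$
If $4\nmid a$, the second summand is at most $-3p/4<-2$, which is impossible. So $4\mid a$.

For $n=2$ the inequality forces $a=0$. For $n=0$ we reduce to $a=0$ by subtracting a multiple of $h$. Then $e=0$ and $x$ is a root of $Q$. So $r\cdot h=4pb'+x\cdot x_0\ne0$, a contradiction.

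After reflections and a sign change, $h$ is nef. For $n=1,2$ it is ample, and by (1) no isotropic class has degree $1$ or $2$. Statement (2) follows from Saint-Donat's theorems [SD].

For $n=0$, the class $h$ defines a genus one fibration with integral fibres. It is not quasi-elliptic, since otherwise $X$ would have Euler number $4$. ∎

Fix a fibration as in (3), with fibre class $F$. For $g\in\{2,3\}$, let $H$ be the polarization in (2) with $H^2=2g-2$. Its general member is a smooth curve of genus $g$. Put $d=H\cdot F$. By (1),
$$p\mid d.\tag{3.1}$$

A class in $F^\perp\setminus\mathbb QF$ restricts to a non-torsion point $s$ on the Jacobian of the generic fibre, because all vertical divisors are multiples of $F$. Let $\tau\in\operatorname{Aut}(X)$ be translation by $s$.

Line bundles of degree zero on a genus one curve are translation invariant, so $\tau$ acts trivially on $F^\perp/\mathbb ZF$. The class $D=\tau^*H-H\in F^\perp$ restricts to $\pm ds$, so $D^2<0$. Writing $\tau^*D=D+aF$, we get
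$$\tau^{j*}H=H+jD+\tbinom j2aF.\tag{3.2}$$
Squaring shows that $a=-D^2/d>0$.

**Proposition 3.2.** *$\operatorname{Sym}^gX$ is primitive.*

*Proof.* Let $\mathbb F\subset k(X^g)^{S_g}$ be stable under the diagonal action of $\operatorname{Aut}(X)$, with transcendence degree less than $2g$. The generic fibre of $X^g\to(\mathbb P^1)^g$ is a torsor under a product $E_1\times\dots\times E_g$ of elliptic curves over $k(u_1,\dots,u_g)$.

The fibration has a singular fibre, so the absolute Galois group of $k(u_i)$ acts nontrivially on the $\ell$-adic Tate module of $E_i$. The Galois group of $k(u_1,\dots,u_g)$ surjects onto the product of these groups. Hence the $E_i$ are pairwise non-isogenous over $k(u_1,\dots,u_g)^{\rm pf}$. Every abelian subvariety over this field is therefore a product of some of the factors. In particular $(s(u_1),\dots,s(u_g))$ generates a dense subgroup.

By (3.2), Lemma 2.2 applies, so $\mathbb F$ is fixed by some $E_i$. Its elements are symmetric, so it is fixed by every $E_i$ and is pulled back from $(\mathbb P^1)^g$.

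The same holds for the fibration with class $\iota^*F$, where $\iota$ is the involution of the double plane. The two fibrations differ, since $F+\iota^*F$ is ample. A function on $X$ constant along both is constant. Applying this in each variable gives $\mathbb F=k$. ∎

Let $f:X^{[g]}\dashrightarrow|H|=\mathbb P^g$ send $Z$ to the unique curve through $Z$.

**Lemma 3.3.** *Suppose $j>0$ and $\tau^j$ acts trivially on $\operatorname{Pic}X/p^2$. Then*
$$(f,f\tau^j):X^{[g]}\dashrightarrow|H|\times|H|$$
*is dominant of degree prime to $p$.*

*Proof.* Put $H'=\tau^{j*}H\ne H$ and $e=H\cdot H'$. Then $e\equiv2g-2\pmod{p^2}$, and $e>2g-2$ by the Hodge index theorem. Let $C$ be the geometric generic member of $|H|$, and map it to $\mathbb P^g$ by $|H'|$.

For $g=2$ this map is birational onto its image. Otherwise $C$ would be the pullback of a plane curve, forcing $H=H'$. So a general line meets the image in $e$ distinct smooth points.

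For $g=3$ the map is an embedding. The image is nondegenerate because $(H'-H)\cdot H'<0$. A general plane section consists of $e$ distinct points, no three collinear [Ha, IV, Exercise 3.9].

In both cases the degree in question is $\binom eg$. This is congruent modulo $p$ to $\binom{2g-2}g\in\{1,4\}$. ∎

## 4. Rational curves in a family of twisted Jacobians

We use the following facts from [Ar] and [BL1, §2.2]. The flat cohomology group $H^2(X,\mu_p)$ is the group of points of an algebraic group with identity component $\mathbb G_a$. Over any algebraically closed extension of $k$, classes in $H^2(X\times\mathbb A^1,\mu_p)$ correspond bijectively to morphisms from $\mathbb A^1$ to this group.

So there is a $\mu_p$-gerbe $\mathfrak X$ on $X\times\mathbb A^1$ with these properties:

- The gerbes $\mathfrak X_c$, for $c\in k$, have pairwise distinct classes, and $\mathfrak X_0$ is trivial.
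- For every constant $c$ in an algebraically closed extension of $k$, we have $\mathfrak X_{t+c}\cong\mathfrak X_t\wedge\mathfrak X_c$ as families over the $t$-line.

Fix a trivialization of $\mathfrak X_0$. A *twisted sheaf* is a sheaf of weight one on $\mathfrak X$, or on a base change of $\mathfrak X$. The $p$-th power of a twisted line bundle is an ordinary line bundle.

Let $|H|^\circ$ parametrize the smooth curves in $|H|$, and let $K$ be its function field. Let $M\to|H|^\circ$ be the relative $\operatorname{Pic}^0$.

The class $H$ is primitive, $H^2$ is a power of $2$, and $\operatorname{Pic}X$ has odd discriminant. So some line bundle on $X$ has degree one on these curves. We use it to identify Picard varieties of all degrees. Then
$$Z\longmapsto\mathcal O_C(H-Z),\qquad C=f(Z),\tag{4.1}$$
identifies $X^{[g]}$ birationally with $M$.

Let $P\to|H|^\circ\times\mathbb A^1$ parametrize the twisted line bundles $L$ on these curves with $\deg L^{\otimes p}=0$. Twisted line bundles exist on each geometric fibre by Tsen's theorem, and their deformations are unobstructed. The residue of $\deg L^{\otimes p}$ modulo $p$ is locally constant on the base and vanishes at $t=0$. Hence $P$ is an $M$-torsor, with $P_0=M$. Define
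$$\varphi:P\to M,\qquad L\mapsto L^{\otimes p}.$$
The map $(\varphi,t):P\to M\times\mathbb A^1$ is a torsor under $M[p]$, so it is finite flat of degree $p^{2g}$. On $P_0$ the map $\varphi$ is $[p]$.

**Lemma 4.1.** *Over $K^{\rm pf}$ there is a rational curve $\Gamma\subset\varphi^{-1}(0)$ that surjects onto $\mathbb A^1$. Tensor product gives a surjection*
$$a:M_{K^{\rm pf}}\times\Gamma\to P_{K^{\rm pf}}\qquad\text{with}\qquad\varphi a=[p]\operatorname{pr}_1.$$

*Proof.* The curve $\widetilde\Gamma=\varphi^{-1}(0)\subset P_K$ is finite flat over $\mathbb A^1_K$. Let $(c,L_c)$ be a $\overline K$-point of it. Since $\mathfrak X_{t+c}\cong\mathfrak X_t\wedge\mathfrak X_c$, tensoring with $L_c$ gives an automorphism of $\widetilde\Gamma_{\overline K}$ covering $t\mapsto t+c$. Also $M[p](\overline K)$ acts transitively on the points of each fibre. So the automorphism group is transitive on $\widetilde\Gamma(\overline K)$, and the reduced geometric curve is smooth.

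Let $\Gamma$ be its component through $(0,\mathcal O)$. It is defined over $K^{\rm pf}$ and surjects onto $\mathbb A^1$. A smooth affine curve with infinitely many geometric automorphisms has genus zero. Since $\Gamma$ has a rational point, it is rational. The last assertion holds because $P$ is an $M$-torsor. ∎

## 5. Deforming the automorphism

The automorphism $\tau$ acts birationally on $M$ through (4.1). It does not preserve $H$, so it has no evident action on $P$.

**Proposition 5.1.** *After replacing $\tau$ by a positive power, there is a dominant rational map $\gamma:P\dashrightarrow P$ over $\mathbb A^1$ that is defined at the generic point of $P_0=M$ and restricts there to $\tau$.*

We will express $\tau$ as tensoring by a line bundle on a Fourier–Mukai partner of $X$, and then deform the partner and the line bundle.

*Proof.* **Step 1: a family of stable bundles.** Let $Y$ be the moduli space of rank one torsion-free sheaves $N_y$ with $\chi=d$ on the fibres of $|F|$. It is a smooth projective surface. Its twisted universal sheaf $\mathcal U$ induces an equivalence $\Phi_{\mathcal U}:D^b(Y,\beta)\to D^b(X)$ for some $\beta\in\operatorname{Br}Y$. This is the twisted form of Mukai's theorem [Mu]; see [BL1, §4] for characteristic $p$.

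We also use Mukai's reflection autoequivalence
$$T(G)=\operatorname{Cone}\big(R\Gamma(G)\otimes\mathcal O_X\to G\big).$$
The fibres are integral and $d\ge3$, so $N_y$ is globally generated and $H^1(N_y)=0$. Thus
$$E_y=T(N_y)[-1]=\ker(\mathcal O_X^d\to N_y)$$
is a vector bundle of rank $d$ and determinant $\mathcal O(-F)$. The family $(E_y)$ induces the equivalence $\Phi_0=T\Phi_{\mathcal U}[-1]$.

We claim that $E_y$ is slope stable for the polarization $H+dF$. Its slope is $-1$. Let $E'\subset E_y$ be saturated of rank $0<r<d$, and let $E''$ be its saturation in $\mathcal O^d$. The quotient $\mathcal O^d/E''$ is torsion-free and globally generated, so its first Chern class $\Delta$ is effective or zero. Moreover $c_1(E')=-\Delta-\epsilon F$, where $\epsilon=1$ if $E''\to N_y$ is nonzero and $\epsilon=0$ otherwise.

Every nonzero effective divisor has degree at least $d$ for $H+dF$. If $\Delta=0$, the quotient is a trivial bundle. In that case $E''$ is spanned by sections of $N_y$, so $\epsilon=1$. In all cases the slope of $E'$ is at most $-d/r<-1$, which proves the claim.

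**Step 2: $\tau$ as a tensor product.** Consider the autoequivalence
$$\Xi(G)=\tau_*\big(G(-H)\big)(H).$$
If $N_y$ is a line bundle on a smooth fibre, then $N_y(-H)$ has degree zero, so $\Xi(N_y)\cong N_y$. Hence $\Xi$ induces the identity on $Y$ and sends $\mathcal U$ to $\mathcal U\otimes\mathcal L_0$ for some $\mathcal L_0\in\operatorname{Pic}Y$. Consequently
$$\Psi_0:=\Phi_0\circ(\otimes\mathcal L_0)\circ\Phi_0^{-1}\cong T\,\Xi\,T^{-1}.$$
Replacing $\tau$ by $\tau^j$ replaces $\mathcal L_0$ by $\mathcal L_0^j$.

For general $Z\in X^{[g]}$ we have $R\Gamma(I_Z(H))=k$, so $T(I_Z(H))=\mathcal O_C(H-Z)$. Also $\Xi(I_Z(H))=I_{\tau Z}(H)$. Therefore $\Psi_0$ acts on the general point of $M$ as $\tau$.

**Step 3: deforming $Y$.** By Gabber's theorem there is a nonzero twisted vector bundle $W$ on $X\times\mathbb A^1$. For a twisted complex $G$ on a geometric fibre, put
$$\operatorname{ch}G=\operatorname{ch}(G\otimes W^\vee)/\operatorname{ch}(W_0^\vee)\in\mathbb Q\oplus\operatorname{Pic}(X)_{\mathbb Q}\oplus\mathbb Q.$$
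This is constant in families and agrees with the usual Chern character at $t=0$. It computes $\chi(G,G')$ by the usual Riemann–Roch formula, because $\operatorname{ch}(W\otimes W^\vee)$ is independent of $t$.

The functor $G\mapsto G\otimes W^\vee$ identifies twisted sheaves with modules over an Azumaya algebra. Geometrically Gieseker stable modules with fixed Hilbert polynomial have a quasi-projective moduli scheme over $\mathbb A^1$. This is Simpson's construction, valid in all characteristics by [La, §1]. Let $\mathcal Y\to\mathbb A^1$ be its open and closed part where $\operatorname{ch}=\operatorname{ch}E_y$.

If $G,G'$ are distinct points of a geometric fibre of $\mathcal Y$, then
$$R\operatorname{Hom}(G,G')=0.\tag{5.1}$$
Indeed, $\operatorname{Hom}$ and $\operatorname{Ext}^2$ vanish by stability and Serre duality, and $\chi(G,G')=0$. Since $\Phi_0$ is an equivalence, no nonzero sheaf is orthogonal to all the $E_y$. So the points of $\mathcal Y_0$ are exactly the $E_y$.

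Next, $\mathcal Y\to\mathbb A^1$ is smooth along $\mathcal Y_0$. The obstruction to lifting a twisted deformation $E$ of $E_y$ across a small extension lies in $H^2(\mathcal End\,E_y)$. Its trace is the obstruction to lifting $\det E$. The trace map to $H^2(\mathcal O_X)$ is an isomorphism, being Serre dual to $k\to\operatorname{End}E_y$. By (3.1), $\det E$ is an *untwisted* line bundle. Since $H^1(\mathcal O_X)=0$, it is the constant bundle $\mathcal O(-F)$, which lifts. So the obstruction vanishes.

The bijection $Y\to\mathcal Y_0$ is an isomorphism on tangent spaces, so $\mathcal Y_0=Y$.

We now show that $\mathcal Y$ is proper near $t=0$. By [EGA III, §5.5],
$$\mathcal Y_{k[[t]]}=\mathcal Y'\sqcup\mathcal Y'',$$
where $\mathcal Y'$ is proper with special fibre $Y$. Then $\mathcal Y'$ is smooth over $k[[t]]$. Its universal sheaf $\mathcal E$, which is also twisted along $\mathcal Y'$, is locally free. Define
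$$\Phi(-)=R\operatorname{pr}_{X*}(\mathcal E\otimes-),\qquad\Phi^*(-)=R\operatorname{pr}_{\mathcal Y'*}(\mathcal E^\vee\otimes-)[2].$$
These functors commute with base change, and $\Phi^*$ is left adjoint to $\Phi$. At $t=0$ they are $\Phi_0$ and $\Phi_0^{-1}$. In particular $\operatorname{ch}(\Phi\Phi^*W(jH))=\operatorname{ch}W(jH)$.

If $G$ were a geometric point of $\mathcal Y''$, then (5.1) would give $\Phi^*G=0$. Hence
$$\chi(G,W(jH))=\chi(G,\Phi\Phi^*W(jH))=0\quad\text{for all }j.$$
This is impossible, as $G$ has positive rank. So $\mathcal Y''$ is empty.

By faithful flatness, $\mathcal Y$ is smooth and proper over a Zariski neighbourhood $S\subset\mathbb A^1$ of $0$. After shrinking $S$, the functors $\Phi$ and $\Phi^*$ are defined over $S$.

**Step 4: deforming a power of $\mathcal L_0$.** Choose a $\beta$-twisted vector bundle $R$ of rank $r>0$ on $Y$. The K-theory class $\kappa=[R\otimes\mathcal L_0]-[R]$ has rank zero and determinant $\mathcal L_0^r$.

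The class $[W_0]$ is a unit in $K_0(X)_{\mathbb Q}$. So $j\Phi_0(\kappa)=[W_0]\,\xi$ for some $j>0$ and $\xi\in K_0(X)$. The class $\Phi^*([W]\,\xi)$ has rank zero, so its determinant is an untwisted line bundle $\mathcal L$ on $\mathcal Y_S$. It restricts to $\mathcal L_0^{rj}$ on $Y$. Replacing $\tau$ by $\tau^{rj}$, we may assume $\mathcal L|_Y=\mathcal L_0$.

**Step 5: the map $\gamma$.** Apply $\Psi=\Phi\circ(\otimes\mathcal L)\circ\Phi^*$ to the universal twisted line bundle of degree $g-2$, viewed as a family of sheaves on $X$. This family exists étale locally on $P_S$.

By Step 2, the resulting complex restricts at a general point of $P_0$ to a line bundle of degree $g-2$ on a smooth curve in $|H|$. Near that point it is therefore a flat family of sheaves [Br, Lemma 4.3]. The local resolutions $0\to\mathcal O\to\mathcal O$ of the special member lift by flatness. So the family is a twisted line bundle on a relative divisor, which nearby is smooth and belongs to $|H|$.

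The resulting map to $P$ does not depend on the local choice of universal bundle. It defines $\gamma$ near the generic point of $P_0$, with $\gamma|_{P_0}=\tau$. The closure of its image is irreducible, contains $P_0$ and dominates $\mathbb A^1$. So $\gamma$ is dominant. ∎

## 6. Proof of Theorem A

A unirational smooth projective variety has Picard number equal to $b_2$; see [FL, §1.2]. The Picard number and second Betti number of $X^{[n]}$ each exceed those of $X$ by one. So if $X^{[n]}$ is unirational, $X$ is supersingular.

Conversely, let $X$ be supersingular. If $p=2$ or $\sigma\le9$, then $X$ is unirational by [RS1] and [Zo, Theorem A], and so is $X^{[n]}$. Assume that $p$ is odd and $\sigma=10$. The proof in this case does not use [Zo].

Every $n\ge2$ is a sum of twos and threes, so it suffices to treat $n=g\in\{2,3\}$. By Propositions 2.1 and 3.2, we need only a nontrivial sweep of $M$.

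Pass to further powers of $\tau$ and $\gamma$, so that $\tau$ acts trivially on $\operatorname{Pic}X/p^2$. Since $\Gamma$ is rational over $K^{\rm pf}$, the dominant map
$$\psi=\varphi\circ\gamma\circ a:\ M_{K^{\rm pf}}\times\Gamma\dashrightarrow M$$
defines a sweep. Suppose it is trivial.

Since $\varphi a=[p]\operatorname{pr}_1$, the field $\gamma^*K$ is then algebraic over $\varphi^*k(M)$. So the compositum
$$\mathbb E=\varphi^*k(M)\cdot\gamma^*K\subset k(P)$$
is finite over $\varphi^*k(M)$. The valuation along $P_0$ is trivial on $\varphi^*k(M)$, hence on $\mathbb E$. Restriction to $P_0$ therefore gives a $K$-embedding $\mathbb E\to k(M)$.

The image contains $[p]^*k(M)$, which has index $p^{2g}$. It also contains $K\cdot\tau^*K$, which has index prime to $p$ by Lemma 3.3. Hence $\mathbb E\to k(M)$ is an isomorphism.

Its inverse defines a rational map $\rho:P_K\dashrightarrow M_K$ with $[p]\rho=\varphi$. This is a morphism, because $P_K$ is smooth and $M_K$ is an abelian variety. For each $c\in k$, comparing degrees shows that $\rho:P_{K,c}\to M_K$ is finite of degree one, hence an isomorphism. So $P_c\to|H|^\circ$ has a rational section.

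Restrict this section to a general pencil $\ell\subset|H|$. Since $\operatorname{Br}k(\ell)=0$, it comes from a twisted line bundle on the generic member of the pencil. That curve has function field $k(X)$. So the Brauer class of $\mathfrak X_c$ vanishes over $k(X)$, and hence on $X$.

Thus all the classes $[\mathfrak X_c]$ lie in the finite group $\operatorname{Pic}X/p\subset H^2(X,\mu_p)$. They are pairwise distinct, a contradiction. So $\psi$ is nontrivial. ∎

## 7. Proof of Theorem B

The "only if" direction is in [FL, §1.2 and Theorem 1.4]. For the converse put $m=n+1$. For an abelian variety $B$, let $\Sigma(B)$ be the kernel of the sum map $B^m\to B$. Then $K_n(A)$ is birational to $\Sigma(A)/S_m$.

Isogenies induce surjections between these quotients. So it suffices to treat $M=\Sigma(E\times E)/S_m$, where $E$ is a supersingular elliptic curve.

### Primitivity

Write points of $\Sigma(E\times E)$ as $(x,y)\in\Sigma(E)^2$. Lemma 2.2 applies to the projection to $y$ and the automorphism $(x,y)\mapsto(x+y,y)$.

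Let $\mathbb F\subset k(M)$ be stable under birational automorphisms, with transcendence degree less than $2n$. The reduced identity component of its stabilizer is a nonzero abelian subvariety of $\Sigma(E)$. By rigidity it is defined over $k$, and it is $S_m$-stable. The standard representation of $S_m$ over $\mathbb Q$ is absolutely irreducible, so this subvariety is all of $\Sigma(E)$.

So the functions in $\mathbb F$ depend only on $y$. Exchanging $x$ and $y$ gives $\mathbb F=k$.

### A pencil of abelian surfaces

We use the Moret-Bailly pencil [MB], [KO, §2]. The quotients $J_t=(E\times E)/\alpha_{p,t}$, for $t\in\mathbb P^1$, form a principally polarized family. The generic member has $a$-number one. Some member $J_{t_0}$ is a product $E_1'\times E_2$ with the product polarization.

Symmetric line bundles inducing the polarization form a torsor under the $2$-torsion. This torsor is étale for $p$ odd and infinitesimal for $p=2$. So it has a section after a Frobenius base change of $\mathbb P^1$, which we make.

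Choose an étale isogeny $E_1\to E_1'$ of degree $m$. Pull $E_1\times E_2\to J_{t_0}$ back to an étale isogeny $A\to E\times E$. Then $A$ is superspecial, so $A\cong E\times E$. The quotients $A_t=A/\alpha_{p,t}$ are étale over $J_t$ of degree $m$.

Pulling back the polarization gives ample line bundles $H_t$ on $A_t$ with $h^0(H_t)=m$. On $A_{t_0}=E_1\times E_2$, the bundle $H_{t_0}$ is a product of bundles of degrees $m$ and $1$. The isogenies $A\to A_t$ are purely inseparable, and we use them to identify geometric points.

Let $D_t\subset A_t^m$ be the zero set of $\det(s_i(a_j))$, where the $s_i$ form a basis of $H^0(H_t)$. It is the support of an ample divisor. For general $Z\in M$, define the curve
$$C_t(Z)=\{\xi\in A_t:\ Z+\xi\in D_t\}.$$

**Lemma 7.1.** *Let $t$ be the generic point of $\mathbb P^1$.*

1. *$D_t$ is geometrically irreducible.*
2. *There is a dominant rational map $f_t:K_n(A_t)\dashrightarrow\mathbb P^n$ over $k(t)$ whose generic fibre is birational to a torsor under an abelian variety. The curve $C_t(Z)$ depends only on $f_t(Z)$.*

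The fibration in (2) is the Fourier–Mukai fibration studied over $\mathbb C$ by Gulbrandsen [Gu].

*Proof.* Over $\overline{k(t)}$, an ample line bundle with $\chi=m$ on $A_t$ or on its dual $\widehat A_t$ is the pullback of a principal polarization by an étale isogeny. The target is supersingular with $a$-number one, so it is not a product, and its theta divisor is smooth. Hence the general member of such a linear system is smooth and connected.

(1) The $m$-tuples lying on a smooth member of $|H_t|$ form an irreducible symmetric subset of $D_t$. A general $(m-1)$-tuple lies on a unique member, which is smooth. So the closure of this subset is the only component of $D_t$ dominating $A_t^{m-1}$ under any coordinate projection. Every divisor dominates under at least one such projection, which proves (1).

(2) Let $\widehat H$ be the inverse of the determinant of the Fourier–Mukai transform of $H_t$. It is ample with $\chi=m$. Let $\widehat C$ be a smooth curve algebraically equivalent to $\widehat H$. It has genus $m+1$. Let $L$ be a general line bundle on $\widehat C$ with $\chi(L)=-1$.

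The inverse transform of $L$ is a two-term complex of vector bundles of ranks $r$ and $r+1$. Its differential drops rank where the corresponding twist of $L$ has a section. Effective classes have codimension two in $\operatorname{Pic}^{m-1}\widehat C$, so this happens at only finitely many points. Thus the transform is, up to shift, a torsion-free sheaf of rank one. By its Chern character it is $I_Z\otimes H'$, with $Z$ of length $m$ and $H'$ algebraically equivalent to $H_t$.

The pairs $(\widehat C,L)$ and the pairs $(Z,H')$ each form an irreducible variety of dimension $2m+2$. Since the transform is an equivalence, it identifies dense open subsets of them. These may be taken invariant under translations and tensoring by $\operatorname{Pic}^0$. Those operations permute the fibres of $(Z,H')\mapsto(\sum Z,H')$ transitively. So the identification restricts to the fibre $K_n(A_t)$ over $(0,H_t)$, and it is defined over $k(t)$.

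On this fibre, $\widehat C$ ranges over $|\widehat H|=\mathbb P^n$, and $L$ ranges over a torsor under $\ker(\operatorname{Jac}\widehat C\to\widehat A_t)$. This kernel is an abelian variety, because the dual map is a closed immersion. The latter follows from $H^1(\widehat A_t,Q(-\widehat C))=0$ for all $Q\in\operatorname{Pic}^0\widehat A_t$.

Put $f_t(Z)=\widehat C$. Then $C_t(Z)$ is the preimage of $\widehat C$ under the polarization $A_t\to\widehat A_t$. ∎

### A nontrivial sweep

Let $r$ be the order of the torsor in Lemma 7.1. The torsor has a morphism $c$ to its abelian variety that is geometrically multiplication by $r$ followed by a translation. For $j\ge0$, the formula
$$\mu_j(Z)=Z+j\,c(Z),$$
with addition in the torsor, defines a dominant rational self-map of $K_n(A_t)$ over $k(t)$. For generic $Z$, the points $\mu_j(Z)$ are dense in the $n$-dimensional fibre of $f_t$ through $Z$.

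The function field of $K_n(A_t)$ has perfect closure $k(M)(t)^{\rm pf}$. So each $\mu_j$ is a sweep of $M$ with parameter $t$.

Suppose all these sweeps are trivial. For a generic point $Z$ of $M$, the points $Z_j=\mu_j(Z)$ are then independent of $t$, and each is generic over $k$. We have $C_t(Z_j)=C_t(Z)$ for generic $t$. Both sides are supports of relative divisors near $t_0$, so $C_{t_0}(Z_j)=C_{t_0}(Z)$.

Write $Z=\{(x_i,y_i)\}\subset E_1\times E_2$, and let $o\in E_2$ be the divisor of the degree one factor of $H_{t_0}$. The components of $C_{t_0}(Z)$ parallel to $E_1$ are exactly the curves $E_1\times\{o-y_i\}$. So all the $Z_j$ have the same image as $Z$ in $\operatorname{Sym}^mE_2$.

By density and dimension, the closure of the fibre of $f_t$ through $Z$ is therefore the image of $Z+\Sigma(E_1)$. Hence $C_t(Z+e)=C_t(Z)$ for generic $t$ and general $e\in\Sigma(E_1)$.

For $\xi$ generic in $C_t(Z)$, the point $Z+\xi$ is generic in the irreducible variety $D_t$. So $D_t$ is invariant under $\Sigma(E_1)$. A general coset of $\Sigma(E_1)$ then misses $D_t$, which contradicts ampleness.

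So $M$ has a nontrivial sweep, and Proposition 2.1 completes the proof. ∎

## 8. Moduli spaces of sheaves

The terms "general polarization" and "coprime to $p$" are as in [FL].

**Corollary C.** *The following varieties are unirational.*

1. *The moduli space of semistable sheaves on a supersingular K3 surface, for a general polarization and a Mukai vector $v$ of positive rank, coprime to $p$, with $v^2\ge2$.*
2. *The Albanese fibre of the moduli space of semistable sheaves on a supersingular abelian surface, for a general polarization and a Mukai vector of positive rank, when this fibre has dimension $2n>0$ with $p\nmid n+1$.*
3. *The relative Picard variety $\operatorname{Pic}^j$ of any complete linear system $|H|$ with smooth connected members of genus $g\ge2$ on a supersingular K3 surface $X$, for every $j$.*

*Proof.* By [FL, Theorems 1.3 and 1.4], the varieties in (1) are birational to Hilbert schemes of the surface, and those in (2) are birational to generalized Kummer varieties of supersingular abelian surfaces. Apply Theorems A and B.

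For (3), suppose first that $p=2$, so that $X$ is unirational. Choose nonzero integers $a_i$ with sum $j$. Then $(x_i)\mapsto\mathcal O_C(\sum a_ix_i)$, where $C$ is the curve through the $x_i$, is a dominant map $X^g\dashrightarrow\operatorname{Pic}^j$.

For odd $p$, write $H\cdot\operatorname{Pic}X=c\mathbb Z$, so that $c\mid2g-2$. If $c$ is even, then $H$ is divisible by $2$ and $g$ is odd. Hence $\gcd(c,g)=1$ in all cases. So there are $a\ne0$ and $D\in\operatorname{Pic}X$ with $ag+D\cdot H=j$. The map $L\mapsto L^a(D)$ from $\operatorname{Pic}^g$ to $\operatorname{Pic}^j$ is dominant, and $\operatorname{Pic}^g$ is birational to $X^{[g]}$. ∎

## References

- [Ar] M. Artin, *Supersingular K3 surfaces*, Ann. Sci. École Norm. Sup. 7 (1974).
- [BL1] D. Bragg, M. Lieblich, *Twistor spaces for supersingular K3 surfaces*, arXiv:1804.07282.
- [BL2] D. Bragg, M. Lieblich, *Perfect points on curves of genus one and consequences for supersingular K3 surfaces*, arXiv:1904.04803.
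- [Br] T. Bridgeland, *Equivalences of triangulated categories and Fourier–Mukai transforms*, Bull. London Math. Soc. 31 (1999).
- [Do] I. Dolgachev, *K3 surfaces of Kummer type in characteristic two*, arXiv:2302.13101.
- [EGA III] A. Grothendieck, *Éléments de géométrie algébrique III*, Publ. Math. IHÉS 11 (1961).
- [FL] L. Fu, Z. Li, *Supersingular irreducible symplectic varieties*, arXiv:1808.05851.
- [Gu] M. Gulbrandsen, *Lagrangian fibrations on generalized Kummer varieties*, Bull. Soc. Math. France 135 (2007).
- [Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.
- [HT] B. Hassett, Y. Tschinkel, *Abelian fibrations and rational points on symmetric products*, Internat. J. Math. 11 (2000).
- [KO] T. Katsura, F. Oort, *Families of supersingular abelian surfaces*, Compositio Math. 62 (1987).
- [La] A. Langer, *Semistable modules over Lie algebroids in positive characteristic*, arXiv:1311.2794.
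- [Li] C. Liedtke, *Supersingular K3 surfaces are unirational*, arXiv:1304.5623.
- [MB] L. Moret-Bailly, *Familles de courbes et de variétés abéliennes sur $\mathbb P^1$*, Astérisque 86 (1981).
- [Mu] S. Mukai, *On the moduli space of bundles on K3 surfaces I*, in *Vector Bundles on Algebraic Varieties* (Bombay, 1984).
- [RS1] A. Rudakov, I. Shafarevich, *Supersingular K3 surfaces over fields of characteristic 2*, Izv. Akad. Nauk SSSR 42 (1978).
- [RS2] A. Rudakov, I. Shafarevich, *Surfaces of type K3 over fields of finite characteristic*, J. Soviet Math. 22 (1983).
- [SD] B. Saint-Donat, *Projective models of K-3 surfaces*, Amer. J. Math. 96 (1974).
- [Sh] T. Shioda, *Some results on unirationality of algebraic surfaces*, Math. Ann. 230 (1977).
- [Zo] H. Zou, *Rational multisections and unirationality of supersingular K3 surfaces*, arXiv:2611.26115.
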